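\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\ii}{\mathsf{i}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\wt}{wt}

\begin{document}
\title[Non-integral Slopes]{Frequency of Non-integral Slopes of Modular Forms at Irregular Primes}
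\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In \cite{Go} Gouv\^ea found that almost all the $p$-adic slopes of $T_p$ in his tables were integers, and asked how often this happens. In \cite{Bu} Buzzard predicted that the slopes on $S_k(\Gamma_0(N))$ are always integers when $p$ is $\Gamma_0(N)$-regular, and in \cite{BP} Bergdall and Pollack found a non-integral slope in one weight at every irregular prime. In this paper we prove that at every irregular prime $p\ge5$ it is false that almost all slopes are integers: a positive proportion of them are not. We exhibit intervals between consecutive integers, whose number grows linearly with $k$, and count the slopes in each of them exactly. For instance, in every large even weight at least $2.5\%$ of the $59$-adic slopes of level one lie in $\frac12+\Z$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction, Notation and Main Results}

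\subsection{Introduction}

Fix a prime $p$ and a positive integer $N$ prime to $p$. The \emph{slopes} of weight $k$ are the $p$-adic valuations of the eigenvalues of $T_p$ on $S_k(\Gamma_0(N))$. This paper concerns their denominators as $k$ grows.

Gouv\^ea \cite{Go} computed the slopes for $N=1$, $p\le100$ and $k\le500$. Nearly all of them were integers. The only exceptions occurred for $p=59$ and $p=79$, where pairs of half-integers appeared along certain ``trains'' of weights. The last question of \cite[\S2]{Go} asks how often the slopes are integral.

Later work divided this question in two, according to the restriction at $p$ of the mod $p$ Galois representation of an eigenform. If this restriction is reducible, a conjecture of Breuil, Buzzard and Emerton predicts an integral slope. For $p\ge11$ and under a genericity hypothesis, this is a theorem of Liu, Truong, Xiao and Zhao \cite{LTXZ}, whose ghost theorem was extended to non-generic cases by Wang \cite{Wa}.

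Irreducible restrictions occur, for odd $p$, exactly when $p$ is not $\Gamma_0(N)$-regular in the sense of Buzzard \cite{Bu}, and here much less is known. Bergdall and Pollack \cite{BP} showed that at such a prime some weight has a slope strictly between $0$ and $1$. On the local side, reductions of crystalline representations have been computed for slopes in $(0,1)$ and $(1,2)$ (\cite{BG1}, \cite{BhG}), and in many cases for fractional slopes below $p-1$ (\cite{Ar}, \cite{BGV}). They are also known for slopes larger than about $k/p$ (\cite{BLZ}, \cite{BL}). These ranges miss almost all eigenforms. The number of slopes below a fixed bound stays bounded as $k$ grows, and the slopes are expected to spread over $[0,k/(p+1)]$.

In this paper we treat the irreducible case throughout that interval, and show that non-integral slopes have positive density. The local part of the proof starts from Kisin's $\varphi$-module \cite{Ki}, as in the work of Bergdall and Levin \cite{BL}. We trivialize it on one annulus by means of the classical Pad\'e approximants to a power of $z$ at $z=1$. The existence of a lattice of the required shape then comes down to divisibility properties of binomial coefficients, and to a successive approximation of the kind used by Kedlaya \cite[\S6.1]{Ke}. The global part counts eigenforms by means of the results of Pa\v{s}k\=unas \cite{Pa1,Pa2} and Rozensztajn \cite{Ro}. The problem of counting eigenforms on a component of a crystalline deformation space is also studied in \cite{DMP}.

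\subsection{Notation}

From now on $p\ge5$. The weight $k\ge2$ is even, and $h=k-1$. We write $v$ for the valuation of $\overline{\Q}_p$ with $v(p)=1$, and $(c)_n=c(c+1)\cdots(c+n-1)$. Implied constants depend only on $p$ and $N$.

Slopes and eigenforms are always counted with multiplicity in $S_k(\Gamma_0(N))$. We write

\begin{itemize}
\item $\nn(k)$ for the number of slopes of weight $k$ lying in $\Q\smallsetminus\Z$;
\item $\mm(k)$ for the number of eigenvalues of $T_p$ in weight $k$ which are not $p$-adic units;
\item $\ii(k)$ for the number of eigenforms of weight $k$ whose mod $p$ Galois representation is irreducible on $G_{\Q_p}=\mathrm{Gal}(\overline{\Q}_p/\Q_p)$.
\end{itemize}
Sums over weights run over even integers. The prime $p$ is \emph{$\Gamma_0(N)$-regular} if $\mm(w)=0$ for $2\le w\le(p+3)/2$. Recall that
\[
\dim S_k(\Gamma_0(N))=\frac{k}{12}\,[SL_2(\Z):\Gamma_0(N)]+O(1).
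\]

Let $\omega$ and $\omega_2$ be the fundamental characters of levels one and two. If $p+1\nmid t$, then $\ind(\omega_2^t)$ is the irreducible representation of $G_{\Q_p}$ with determinant $\omega^t$ whose restriction to inertia is $\omega_2^t\oplus\omega_2^{pt}$. For $v(a)>0$, we denote by $V_{k,a}$ the usual crystalline representation of weight $k$ and Frobenius trace $a$, recalled in Section \ref{sec:phi}, and by $\overline V_{k,a}$ its semisimplified reduction. It is the restriction to $G_{\Q_p}$ of the representation attached to any eigenform of weight $k$ with $T_p$-eigenvalue $a$ (\cite{Sc}).

\subsection{Main Results}

Put
\[
c_p=1-\frac4p-\frac{2}{p(p-1)},\qquad
c'_{p,k}=\begin{cases}\dfrac{p-1}{p^2}-\dfrac{2}{p(p-1)}& p\nmid k(k-1),\\[2mm] 0& p\mid k(k-1).\end{cases}
\]
As $p\ge5$, the constant $c_p$ is positive, and so is $c'_{p,k}$ in the first case.

\begin{thm}\label{thm:density}
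For every $p\ge5$ and every $N$ prime to $p$,
\[
\nn(k)\ \ge\ \frac{4k}{p^2-1}\Bigl(c'_{p,k}\,\mm(2)+c_p\sum_{w=4}^{p-1}\mm(w)\Bigr)-O(\log k).
\]
In particular, if $p$ is not $\Gamma_0(N)$-regular, then
\[
\liminf_{k\to\infty}\frac{\nn(k)}{\dim S_k(\Gamma_0(N))}>0
\]
along the even $k$ with $p\nmid k(k-1)$. If $\mm(w)>0$ for some $4\le w\le p-1$, this holds along all even $k$.
\end{thm}

To see how close this bound is to the truth, we recall the conjecture mentioned above (\cite[Conjecture 4.1.1]{BG2}).

\begin{conjecture}\label{conj:BBE}
If $k$ is even and $v(a)\in\Q\smallsetminus\Z$, then $\overline V_{k,a}$ is irreducible.
\end{conjecture}

The conjecture implies $\nn(k)\le\ii(k)$, and we will see in Lemma \ref{lem:mass} that
\begin{equation}\label{eq:mass}
\ii(k)=\frac{4k}{p^2-1}\sum_{w=2}^{p-1}\mm(w)+O(1).
\end{equation}
Thus, when $\mm(2)=0$, our bound is within a factor $c_p=1-O(1/p)$ of the largest value allowed by the conjecture. We neither use nor prove Conjecture \ref{conj:BBE}, and we do not determine the exact asymptotic size of $\nn(k)$.

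Theorem \ref{thm:density} follows from an exact count. To an integer $j\ge1$ we attach the integers $A$ and $\delta$ determined by
\[
h-2j=(p-1)A-\delta,\qquad \delta\in\{1,3,\dots,p-2\},
\]
and we call $\delta$ the \emph{type} of $j$. We also put
\[
B=pA-\delta,\qquad C=A-j,\qquad D=B+j=C+h.
\]

\begin{defn}\label{def:good}
The index $j$ is \emph{good} for $k$ if $1\le j<A$ and the following conditions hold:

$(i)$ $v(A+l)\le l$ for all $l\ge0$, and $v(A-1-l)\le l$ for $0\le l\le A-2$.

$(ii)$ $v(D)=0$. Moreover $v(C)=0$ if $\delta\ge3$, and $v(C)=1$ if $\delta=1$.

For a good index we put
\[
s=s(j)=j+v\binom{A-1}{j}-v\binom{D}{j}.
\]
\end{defn}

\begin{thm}\label{thm:interval}
Let $j$ be good for $k$, of type $\delta$, and let $s=s(j)$.

$(i)$ If $s-1<v(a)<s$, then $\overline V_{k,a}\simeq\ind(\omega_2^{(p+1)j-\delta})$.

$(ii)$ Exactly $\mm(\delta+1)+\mm(p+2-\delta)$ slopes of weight $k$ lie in the open interval $(s-1,s)$.
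\end{thm}

If the number in $(ii)$ is $2$, then both slopes equal $s-\frac12$, because the characteristic polynomial of $T_p$ has rational coefficients. The case $A<p$ gives Gouv\^ea's trains.

\begin{cor}\label{cor:trains}
Let $w$ be even with $4\le w\le p-1$, and let $1\le j<n\le p-1$ with $j\ne p+2-w$. Put $s=j$ if $j<p+2-w$, and $s=j-1$ otherwise. Then in weight
\[
k=w+(n-1)(p+1)-2(n-j)
\]
exactly $\mm(w)+\mm(p+3-w)$ slopes lie in $(s-1,s)$.
\end{cor}

\begin{example}
We illustrate these results in three cases.
\begin{enumerate}
\item Let $N=1$ and $p=59$. The tables in \cite{Go} give $\mm(16)=\mm(46)=1$. The slopes produced by the types $15$ and $45$ lie in $\frac12+\Z$, and their lower density among all slopes is at least $\frac{4}{145}c_{59}>0.025$.
\item For the same $N$ and $p$, Corollary \ref{cor:trains} with $w=16$ and $n=4$ gives pairs of slopes $\frac12,\frac32,\frac52$ in weights $190,192,194$, as in \cite{Go}. Outside the range of those tables the pattern shifts. For $w=46$, $n=17$ and $j=16$ we get a pair of slope $\frac{29}2$ in weight $1004$, where the observed pattern would put $\frac{31}2$.
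\item If $N$ is the conductor of an elliptic curve over $\Q$, then $\mm(2)>0$ for infinitely many $p$ by Elkies' theorem \cite{El}. Theorem \ref{thm:density} applies to all such $p\ge5$.
\end{enumerate}
\end{example}

\section{Preliminaries}

\subsection{Crystalline Representations and $\varphi$-modules}\label{sec:phi}

Let $L$ be a finite extension of $\Q_p$, and let $a\in L$ with $v(a)>0$. Let $\mathbf D_{k,a}=Le_1\oplus Le_2$ be the filtered $\varphi$-module with $\varphi(e_1)=p^he_2$ and $\varphi(e_2)=-e_1+ae_2$, whose filtration jumps at $0$ and $h$ and has $\mathrm{Fil}^h=Le_1$. Then $V_{k,a}$ is defined by $D_{\mathrm{cris}}(V_{k,a}^*)=\mathbf D_{k,a}$. Its determinant is the $h$-th power of the cyclotomic character.

Assume that $v(a)<h/2$. The eigenvalues $\alpha,\beta$ of $\varphi$ then lie in $L$, and we order them so that $v(\alpha)=v(a)$. We have $\alpha\beta=p^h$, and we may scale the eigenvectors so that $e_1=e_\alpha+e_\beta$.

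Let $G_\infty$ be the absolute Galois group of $\Q_p(p^{1/p^\infty})$, for a fixed compatible system of roots. On series in a variable $u$, we let $\varphi$ act $L$-linearly by $u\mapsto u^p$. Let $\OO_{\mathcal E}$ be the $p$-adic completion of $\OO_L((u))$. A matrix $\Phi\in GL_2(\OO_{\mathcal E})$ defines an \'etale $\varphi$-module, with a basis $\mathbf b$ such that $\varphi(\mathbf b)=\mathbf b\Phi$. We write $\mathbf T(\Phi)$ for the representation of $G_\infty$ attached to it by Fontaine's covariant equivalence \cite{Fo}.

Let $\NN$ be the dual of Kisin's module $\mathcal M(\mathbf D_{k,a})$. It is a vector bundle of rank two on the open unit disc, with an isomorphism $\varphi^*\NN\simeq\NN$ away from $u=p$. We use two of its properties (\cite[\S1.2, \S1.3 and Proposition 2.1.5]{Ki}).

\begin{itemize}
\item[(K1)] On the annulus $\mathfrak A=\{\frac12\le v(u)\le\frac p2\}$, the sections of $\NN$ are the elements $fe_\alpha^*+ge_\beta^*$, with $f,g$ analytic on $\mathfrak A$ and $f+g$ divisible by $(u-p)^h$. The Frobenius is induced by $\varphi(e_\alpha^*)=\alpha^{-1}e_\alpha^*$ and $\varphi(e_\beta^*)=\beta^{-1}e_\beta^*$.
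\item[(K2)] Over the Robba ring, $\NN$ is the base change of an \'etale $\varphi$-module over the bounded Robba ring, whose associated representation is $V_{k,a}|_{G_\infty}$.
\end{itemize}

\begin{lem}\label{lem:glue}
Let $\mathbf b$ be a basis of $\NN$ on $\mathfrak A$, and write $\varphi(\mathbf b)=\mathbf b\Phi$ on the circle $v(u)=\frac12$. Assume that the entries of $\Phi$ and $\Phi^{-1}$ are Laurent series with coefficients in $\OO_L$ which converge for $0<v(u)\le\frac12$. Then $\mathbf T(\Phi)$ is isomorphic to a $G_\infty$-stable lattice in $V_{k,a}$.
\end{lem}

\begin{proof}
The pair $\varphi(\mathbf b)\Phi^{-1}$ is a basis of $\NN$ on $\frac1{2p}\le v(u)\le\frac12$, and it agrees with $\mathbf b$ on the circle $v(u)=\frac12$. Repeating this step extends $\mathbf b$ to a basis on $0<v(u)\le\frac p2$, with Frobenius matrix $\Phi$ on $0<v(u)\le\frac12$. Base change from the bounded Robba ring to the Robba ring is fully faithful on \'etale $\varphi$-modules (\cite[Theorem 6.3.3]{Ke}). Hence the \'etale $\varphi$-module defined by $\Phi$ is isomorphic to the one in (K2).
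\end{proof}

\subsection{Supersingular Representations}\label{sec:ss}

Let $G=GL_2(\Q_p)$ and $K=GL_2(\Z_p)$, and let $Z$ be the centre of $G$. Let $\zeta$ be the character of $Z$ with $\zeta(p)=1$ and $\zeta(t)=t^{k-2}$ for $t\in\Z_p^\times$. Our smooth representations of $G$ and $K$ are on torsion $\Z_p$-modules and have central character $\zeta$. The irreducible ones of $K$ have the form $\Sym^{w-2}\F_p^2\otimes\det^c$ with $2\le w\le p+1$, and we call $w$ their \emph{weight}. Put $\Theta=\Sym^{k-2}\Z_p^2$. We write $T$ for the usual Hecke operator on the compact induction $\ind_{KZ}^G$ of $\Theta$, or of an irreducible representation of $K$.

For smooth representations $\Pi$ of $G$ and $\lambda$ of $K$, with $\lambda$ of finite length, put
\[
M_\Pi(\lambda)=\Hom_K(\lambda,\Pi)^\vee,\qquad M_\Pi(\Theta)=\varprojlim M_\Pi(\Theta/p^n),
\]
where $\vee$ denotes the Pontryagin dual.

Let $\overline\rho:G_{\Q_p}\to GL_2(\F_p)$ be a twist of $\ind(\omega_2^\delta)$ by a power of $\omega$, with $1\le\delta\le p-2$ and $\det\overline\rho=\omega^h$. Let $R$ be its universal deformation ring with determinant the $h$-th power of the cyclotomic character. Let $R_k$ be the reduced, $p$-torsion free quotient of $R$ parametrizing the deformations $V_{k,a}$. Let $\pi$ be the supersingular representation of $G$ corresponding to $\overline\rho$. We need the following results.

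\begin{itemize}
\item[(S1)] The $K$-socle of $\pi$ is $\sigma_1\oplus\sigma_2$, where $\sigma_1$ and $\sigma_2$ have weights $\delta+1$ and $p+2-\delta$. The operator $T$ is injective on $\ind_{KZ}^G\sigma_i$, with cokernel $\pi$ (\cite{Br}).
\item[(S2)] If $\overline V_{k,a}\simeq\overline\rho$ and $v(a)<(h-1)/2$, then the image of $\ind_{KZ}^G(\Theta\otimes\OO_L)$ in $\ind_{KZ}^G(\Theta\otimes L)/(T-a)$ is a lattice with reduction $\pi$ (\cite{BB}, \cite{Be}).
\item[(S3)] Every locally admissible smooth representation is the direct sum of one all of whose irreducible subquotients are $\pi$, and one having no subquotient $\pi$. The injective envelope $J$ of $\pi$ in this category has endomorphism ring $R$ (\cite[\S5.5 and \S6]{Pa1}).
\item[(S4)] The functor $M_J$ is exact. It vanishes on all irreducible representations of $K$ other than $\sigma_1,\sigma_2$, and $M_J(\sigma_i)\simeq R/\mathfrak p_i$, where $R/\mathfrak p_i$ is a power series ring in one variable over $\F_p$. The module $M_J(\Theta)$ is finitely generated and faithful over $R_k$. After inverting $p$ it is locally free of rank one, and $T$ acts on its fibre at $V_{k,a}$ by $a$ (\cite[\S5 and \S6]{Pa2}; see also \cite[\S2 and \S4]{CEGGPS}).
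\item[(S5)] The set $\{a\mid\overline V_{k,a}\simeq\overline\rho\}$ is a finite union of open discs with finitely many closed discs removed, and $R_k[1/p]$ is the ring of bounded analytic functions on it (\cite{Ro}).
\end{itemize}

\subsection{Cohomology of Modular Curves}\label{sec:coh}

Take the direct limit of the groups $H^1(\,\cdot\,,\Q_p/\Z_p)$ of the modular curves of tame level $\Gamma_0(N)$ and increasing level at $p$ (see \cite{Em}). It is the direct sum of its localizations at finitely many maximal ideals of the Hecke algebra away from $Np$. A subscript ``irr'' will mean that we keep only the maximal ideals whose Galois representation is absolutely irreducible on $G_{\Q_p}$. Let $\HH$ be the $\zeta$-eigenspace of this part of the limit. It is an admissible smooth representation of $G$.

Cohomology in degree zero is Eisenstein, and $H^2(\Gamma_0(N),\,\cdot\,)$ vanishes on $p$-primary modules because $p\ge5$. Therefore
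\[
\Hom_K(\lambda,\HH)=H^1(\Gamma_0(N),\lambda^\vee)_{\mathrm{irr}},
\]
and this is an exact functor of $\lambda$. In other words, $\HH$ is injective among the smooth representations of $K$ with central character $\zeta$. Under this identification $T$ corresponds to $T_p$. By the Eichler--Shimura isomorphism, $M_\HH(\Theta)$ is free of rank $2\ii(k)$ over $\Z_p$, and the eigenvalues of $T$ on it are the $T_p$-eigenvalues of the forms counted by $\ii(k)$, each taken twice.

In weights $2\le w\le p+1$, an eigenform is non-ordinary if and only if its mod $p$ representation is irreducible on $G_{\Q_p}$ (\cite[Theorems 2.5 and 2.6]{Ed}). The latter condition is unchanged by twisting. Hence, for $\sigma$ irreducible of weight $w$,
\begin{equation}\label{eq:lowweight}
\dim\Hom_K(\sigma,\HH)=2\mm(w),\quad\text{and $T$ is nilpotent on this space.}
\end{equation}

\begin{lem}\label{lem:mass}
We have $\mm(p+1)=\mm(2)$, and \eqref{eq:mass} holds.
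\end{lem}

\begin{proof}
By Shapiro's lemma,
\[
H^1(\Gamma_0(Np),\F_p)_{\mathrm{irr}}=H^1(\Gamma_0(N),\F_p\oplus\Sym^{p-1}\F_p^2)_{\mathrm{irr}}.
\]
The right side has dimension $2\mm(2)+2\mm(p+1)$. Forms of weight two and level $Np$ which are new at $p$ are ordinary, so the left side has dimension $4\mm(2)$. This gives the first claim.

Let $\lambda$ be the direct sum of the $p-1$ principal series of $GL_2(\F_p)$ with central character $\zeta$. It has dimension $p^2-1$. On non-central $p$-regular elements its Brauer character vanishes, while that of $\Theta/p$ is bounded independently of $k$. So $\Theta/p$ and $\frac{k-1}{p^2-1}\lambda$ have the same Jordan--H\"older multiplicities up to $O(1)$. For each even $w$ with $2\le w\le p-1$, two of the summands of $\lambda$ account for a pair of constituents of weights $w$ and $p+3-w$. Exactness and \eqref{eq:lowweight} give
\[
\ii(k)=\frac{2k}{p^2-1}\sum_{w=2}^{p-1}\bigl(\mm(w)+\mm(p+3-w)\bigr)+O(1),
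\]
which is \eqref{eq:mass} by the first claim.
\end{proof}

\section{Lattices in $V_{k,a}$}\label{sec:local}

Throughout this section $j$ is a good index of type $\delta$, and $s=s(j)$. We put $\bar\delta=p+1-\delta$, so that $\bar\delta\ge3$.

\subsection{Divisibility}

\begin{lem}\label{lem:poch}
Let $c,d$ be integers and $n\ge1$, with $(d)_n\ne0$. Then
\[
v\bigl((c)_n/(d)_n\bigr)\ge-\max_{0\le l<n}v(d+l).
\]
\end{lem}

\begin{proof}
For each $t\ge1$, the numbers of multiples of $p^t$ in two blocks of $n$ consecutive integers differ by at most one. The block starting at $d$ contains no such multiple once $t$ exceeds the maximum.
\end{proof}

Our formulas will involve the four quotients
\[
Q_1(n)=\frac{(-D)_n}{(-B)_n},\quad Q_2(n)=\frac{(C)_n}{(B+1)_n},\quad
Q_3(n)=\frac{(-D)_n}{(1-A)_n},\quad Q_4(n)=\frac{(C)_n}{(A)_n}.
\]
We use $Q_1,Q_4$ for $0\le n\le h-j+1$, and $Q_2,Q_3$ for $0\le n\le j$. The denominators are nonzero in these ranges, as $B-(h-j)=A-j=C\ge1$.

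\begin{lem}\label{lem:Q}
The numbers $Q_1(1)$ and $Q_2(1)$ are $p$-adic units. For $n\ge1$ we have
\[
v(Q_1(n)),\ v(Q_2(n))\ge-\frac{n-1}2,
\]
\[
v(Q_3(n))\ge-(n-1),\qquad v(Q_4(n))\ge v(C)-(n-1).
\]
\end{lem}

\begin{proof}
We have $v(A)=v(B)=v(D)=0$. Also $v(B+1)=v(C)$, since $B+1=pA$ when $\delta=1$. This proves the first claim. For the others we apply Lemma \ref{lem:poch} and condition $(i)$ of Definition \ref{def:good}.

Up to sign, the factors in the denominator of $Q_1(n)$ are the positive integers $B-l$ with $0\le l<n$. If $p\mid B-l$, then $B-l=p(A-1-l')$ with $0\le l'\le A-2$, and $l=p-\delta+pl'\ge2+2l'$. Hence $v(B-l)\le1+l'\le l/2$.

Next, $Q_2(n)=Q_2(1)\cdot(C+1)_{n-1}/(B+2)_{n-1}$. The factors in the last denominator are $B+1+l$ with $1\le l<n$. If $p\mid B+1+l$, then $B+1+l=p(A+l')$ with $l'\ge0$, and $l=\delta-1+pl'$. As $l\ge1$, either $\delta\ge3$ or $l'\ge1$. In both cases $l\ge2+2l'$, so again the valuation is at most $l/2$.

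The bound for $Q_3$ is immediate. For $Q_4$, write $Q_4(n)=\frac CA\cdot(C+1)_{n-1}/(A+1)_{n-1}$.
\end{proof}

Note that $s=j+v(Q_2(j))$, so $s\ge1$ by the lemma. On the other hand $s\le j+\log_p(A-1)\le j+A-2$. Since $A\ge2$, we get
\begin{equation}\label{eq:small}
h-2s\ge(p-3)A+4-\delta\ge p.
\end{equation}
For the rest of the section we fix $a\in L$ with $s-1<v(a)<s$, and put
\[
\nu=s-v(a)\in(0,1).
\]
By \eqref{eq:small}, the discussion of Section \ref{sec:phi} applies to $a$.

\subsection{Formulas}

Put $z=u/p$. The set $\Sigma=\{0,\dots,j\}\sqcup\{A,\dots,D\}$ has $h+2$ elements. For $n\in\Sigma$, let $c_n=\prod_{n'\in\Sigma,\,n'\ne n}(n-n')^{-1}$, and define
\[
Y=\begin{pmatrix}
\sum_{n=0}^{j}(n-j)c_nz^n&\ \sum_{n=0}^{j}nc_nz^n\\[2mm]
\sum_{n=A}^{D}(n-j)c_nz^n&\ \sum_{n=A}^{D}nc_nz^n
\end{pmatrix}.
\]
Put $\kappa_1=-jc_0$, $\kappa_2=Ac_A$, $\kappa_3=Bc_D$ and $\kappa_4=jc_j$. We define $P_0\in M_2(\Q[z])$ and $P_\infty\in M_2(\Q[z^{-1}])$ by
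\begin{equation}\label{eq:factor}
Y=\begin{pmatrix}\kappa_1&0\\0&\kappa_2z^A\end{pmatrix}P_0
=\begin{pmatrix}0&\kappa_4z^j\\\kappa_3z^D&0\end{pmatrix}P_\infty.
\end{equation}
The constant term of $P_0$ is lower triangular unipotent, and that of $P_\infty$ is upper triangular unipotent.

\begin{lem}\label{lem:coeff}
Up to the signs of the entries, the coefficient of $z^i$ in $P_0$ is
\[
\begin{pmatrix}\binom{j-1}{i}Q_3(i)&\binom{j-1}{i-1}Q_3(i)\\[1mm]
\binom{h-j}{i}Q_4(i+1)&\binom{h-j}{i}Q_4(i)\end{pmatrix},
\]
and the coefficient of $z^{-i}$ in $P_\infty$ is
\[
\begin{pmatrix}\binom{h-j}{i}Q_1(i)&\binom{h-j}{i}Q_1(i+1)\\[1mm]
\binom{j-1}{i-1}Q_2(i)&\binom{j-1}{i}Q_2(i)\end{pmatrix}.
\]
Here an entry is zero whenever its binomial coefficient is. Moreover, $\kappa_1/\kappa_4=\pm Q_2(j)$.
\end{lem}

\begin{proof}
We have
\[
c_n=\pm\frac{(A-1-n)!}{n!\,(j-n)!\,(D-n)!}\quad(n\le j),\qquad
c_n=\pm\frac{(n-j-1)!}{n!\,(n-A)!\,(D-n)!}\quad(n\ge A).
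\]
As $D-A=h-j$, it follows that, up to sign,
\begin{align*}
\frac{c_i}{c_0}&=\binom jiQ_3(i),&\frac{c_{A+i}}{c_A}&=\binom{h-j}i\frac{(C)_i}{(A+1)_i},\\
\frac{c_{j-i}}{c_j}&=\binom jiQ_2(i),&\frac{c_{D-i}}{c_D}&=\binom{h-j}i\frac{(-D)_i}{(1-B)_i}.
\end{align*}
Multiply the first line by $\bigl(\frac{j-i}j,\frac ij\bigr)$ and $\bigl(\frac{C+i}A,\frac{A+i}A\bigr)$ respectively to obtain the two rows of $P_0$. Multiply the second line by $\bigl(\frac ij,\frac{j-i}j\bigr)$ and $\bigl(\frac{B-i}B,\frac{D-i}B\bigr)$ to obtain the second and the first row of $P_\infty$. The last claim is the case $i=j$ of the formula for $c_{j-i}/c_j$.
\end{proof}

\begin{lem}\label{lem:basis}
The pair $(e_\alpha^*,e_\beta^*)Y$ is a basis of $\NN$ on $\mathfrak A$, and $\kappa_1\kappa_2=\kappa_3\kappa_4$.
\end{lem}

\begin{proof}
By Lagrange interpolation, $\sum_{n\in\Sigma}c_nq(n)=0$ for every polynomial $q$ of degree at most $h$. So the sum of either column of $Y$ is killed at $z=1$ by $(z\frac{d}{dz})^i$ for $0\le i<h$, and is therefore divisible by $(1-z)^h$. By (K1) the columns define sections of $\NN$, and $(1-z)^h$ divides $\det Y$.

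By \eqref{eq:factor}, the lowest term of $\det Y$ is $\kappa_1\kappa_2z^A$ and its highest term is $-\kappa_3\kappa_4z^{A+h}$. Hence $\det Y=\kappa_1\kappa_2z^A(1-z)^h$. This gives the second claim, as $h$ is odd. It also gives the first, since the condition in (K1) has colength $h$.
\end{proof}

Now put
\[
x=\frac{p^j\kappa_1}{\alpha\kappa_4},\qquad y=\frac px,\qquad
\Delta=\begin{pmatrix}1&0\\0&x\end{pmatrix},\qquad
W=\begin{pmatrix}0&u^\delta\\1&0\end{pmatrix}.
\]
By Lemma \ref{lem:coeff}, $v(x)=\nu$ and $v(y)=1-\nu$. For a matrix $X$ we write
\[
X^\natural=\Delta^{-1}X\Delta,\qquad \tau(X)=W\varphi(X)W^{-1}.
\]

\begin{cor}\label{cor:frob}
On the circle $v(u)=\frac12$, the matrix of $\varphi$ in the basis $(e_\alpha^*,e_\beta^*)Y\Delta$ is
\[
(P_\infty^\natural)^{-1}\,\tau(P_0^\natural)\cdot u^{-j}W.
\]
\end{cor}

\begin{proof}
In the basis of Lemma \ref{lem:basis} the matrix is $Y^{-1}\,\mathrm{diag}(\alpha^{-1},\beta^{-1})\,\varphi(Y)$. By \eqref{eq:factor} this equals $P_\infty^{-1}W'\varphi(P_0)$, where $W'$ is antidiagonal. Its lower left entry is $\alpha^{-1}\kappa_1\kappa_4^{-1}z^{-j}=xu^{-j}$. As $\varphi(z)=u^p/p$, its upper right entry is
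\[
\beta^{-1}\kappa_2\kappa_3^{-1}\,p^{D-A}u^{pA-D}=\alpha\,\kappa_4\kappa_1^{-1}p^{-j}u^{\delta-j}=x^{-1}u^{\delta-j}.
\]
Thus $W'=u^{-j}\Delta W\Delta^{-1}$, and it remains to conjugate by $\Delta$.
\end{proof}

\subsection{Lattices}

A \emph{monomial} is a matrix $e=u^nE_{il}$, where $n\in\Z$ and $E_{il}$ is a matrix unit. Its \emph{degree} is the pair $(m,n)$ with $m=n+i-l$. Degrees add in nonzero products. We call $e$ \emph{positive} if $m+n>0$ and \emph{negative} if $m+n<0$. Since $|m-n|\le1$, a positive monomial has $m,n\ge0$ and a negative one has $m,n\le0$. We note that
\begin{equation}\label{eq:nat}
(z^nE_{il})^\natural=x^{-m}y^{-n}\,u^nE_{il}.
\end{equation}
The map $\tau$ is a ring homomorphism, and it maps monomials injectively to monomials. We have $\tau(E_{21})=u^\delta E_{12}$ and $\tau(uE_{12})=u^{p-\delta}E_{21}$. So $\tau$ acts on degrees by
\begin{equation}\label{eq:taudeg}
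(m,n)\longmapsto m\cdot(\delta-1,\delta)+n\cdot(\bar\delta,\bar\delta-1),
\end{equation}
and it preserves the sign of $m+n$.

Put $\epsilon=\frac13\min(\nu,1-\nu)$ and $\eta=\frac\nu2-\epsilon$, so that $0<\eta<\frac12$. For $e$ of degree $(m,n)$ we define
\[
\wt(e)=\frac{m\nu+n(1-\nu)}2-\begin{cases}\eta&m\text{ odd},\\0&m\text{ even}.\end{cases}
\]
Let $\Lambda$ be the ring of $2\times2$ matrices of analytic functions on the circle $v(u)=\frac12$. For $X=\sum_eX_e\,e\in\Lambda$, put
\[
\mu(X)=\min_e\bigl(v(X_e)+\wt(e)\bigr).
\]
The difference $\wt(e)-n/2$ is bounded, so $\Lambda$ is complete for $\mu$. As $\eta>0$, we have $\mu(XX')\ge\mu(X)+\mu(X')$. We write $X=X^++X^-$, where $X^+$ collects the positive monomials and $X^-$ collects all the others. This decomposes $\Lambda$ as $\Lambda^+\oplus\Lambda^-$, and both summands are closed under multiplication.

\begin{lem}\label{lem:contract}
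There is $\gamma>0$ such that $\mu(\tau(X))\ge\mu(X)+\gamma$ for all $X\in\Lambda^+$.
\end{lem}

\begin{proof}
Let $e$ be positive of degree $(m,n)$. If $n=0$, then $m=1$ and $\wt(e)=\epsilon$. Since $\delta-1$ is even, $\wt(\tau e)=(\delta-\nu)/2>\epsilon$.

If $n\ge1$, then \eqref{eq:taudeg} gives
\[
2\bigl(\wt(\tau e)-\wt(e)\bigr)\ge m(\delta-2\nu)+n(\bar\delta-2+2\nu)-2\eta.
\]
For $m=n-1$, $n$, $n+1$, the sum of the first two terms on the right is
\[
(n-1)(p-1)+\bar\delta-2+2\nu,\qquad n(p-1),\qquad n(p-1)+\delta-2\nu
\]
respectively. Each of these is at least $1$, and $2\eta<1$.
\end{proof}

\begin{lem}\label{lem:small}
We have $\mu(P_\infty^\natural-1)\ge\epsilon$ and $\mu(\tau(P_0^\natural)-1)\ge\epsilon$.
\end{lem}

\begin{proof}
Consider a term $qx^by^ce$, with $q\in\Q^\times$, $b,c\in\Z$ and $e$ of degree $(m_e,n_e)$. Put
\[
t=v(q)+b+\frac{m_e}2,\qquad t'=v(q)+c+\frac{n_e}2.
\]
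We claim that if $t,t'\ge0$ and they are not both zero, then the term has $\mu\ge\epsilon$. Indeed, if $m_e$ is even, then $\mu=\nu t+(1-\nu)t'\ge\frac12\min(\nu,1-\nu)$. If $m_e$ is odd, then $t\ge\frac12$, so $\mu\ge\frac\nu2-\eta=\epsilon$. We now check the hypothesis of the claim term by term, using Lemmata \ref{lem:Q} and \ref{lem:coeff} and equation \eqref{eq:nat}.

A term of $P_\infty^\natural-1$ has the form $qx^my^ne$, where $e$ is negative of degree $(-m,-n)$. With $i=\max(m,n)$, the number $q$ is an integer multiple of $Q_1(i)$ or $Q_2(i)$. So $v(q)\ge-(i-1)/2$, while $t=v(q)+m/2$ and $t'=v(q)+n/2$. Both are non-negative, as $\min(m,n)\ge i-1$, and one of them is positive.

A term of $\tau(P_0^\natural)-1$ has the form $qx^{-m}y^{-n}\tau(e)$, where $e$ is positive of degree $(m,n)$. By \eqref{eq:taudeg},
\[
t=v(q)+\frac{m(\delta-3)+n\bar\delta}2,\qquad t'=t+\frac32(m-n).
\]
Let $i=\max(m,n)$. Then $q$ is an integer multiple of $Q_3(i)$ or $Q_4(i)$, so $v(q)\ge-(i-1)$. There are three cases.

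$\bullet$ If $(m,n)=(i,i)$, then $t=t'=v(q)+\frac{i(p-2)}2>0$.

$\bullet$ If $(m,n)=(i-1,i)$, then $t>t'=v(q)+\frac{(i-1)(p-2)}2+\frac{\bar\delta-3}2\ge0$.

$\bullet$ If $(m,n)=(i,i-1)$, then $q$ is a multiple of $Q_4(i)$, and
\[
t'>t=v(q)+\frac{(i-1)(p-2)}2+\frac{\delta-3}2\ge v(C)+\frac{\delta-3}2\ge0.
\]
The last step uses $v(C)=1$ when $\delta=1$.
\end{proof}

\begin{prop}\label{prop:normal}
There is a basis of $\NN$ on $\mathfrak A$ in which the matrix of $\varphi$ is $(1+\Omega)u^{-j}W$, where
\[
\Omega\in\Lambda^-,\qquad\mu(\Omega)\ge\epsilon,\qquad\mu\bigl(\Omega-(1-P_\infty^\natural)\bigr)\ge2\epsilon.
\]
\end{prop}

\begin{proof}
Write $(P_\infty^\natural)^{-1}\tau(P_0^\natural)=1+X$. By Lemma \ref{lem:small} we have $\mu(X)\ge\epsilon$, and $X$ is congruent to $(1-P_\infty^\natural)+(\tau(P_0^\natural)-1)$ modulo elements with $\mu\ge2\epsilon$. The first summand lies in $\Lambda^-$ and the second in $\Lambda^+$. So $X^-$ is congruent to $1-P_\infty^\natural$.

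By Lemma \ref{lem:contract}, the map
\[
S\longmapsto X+\tau(S^+)+X\tau(S^+)-S^+S^-
\]
is a contraction of the complete set $\{S\in\Lambda\mid\mu(S)\ge\epsilon\}$. Its fixed point $S$ satisfies
\[
(1+X)\,\tau(1+S^+)=(1+S^+)(1+S^-).
\]
The matrix $1+S^+$ and its inverse lie in $1+\Lambda^+$. Their entries are therefore power series converging for $v(u)\ge\frac12$, and we may multiply the basis of Corollary \ref{cor:frob} by $1+S^+$. In the new basis the matrix of $\varphi$ is $(1+S^-)u^{-j}W$. Finally,
\[
S^--X^-=\bigl(X\tau(S^+)-S^+S^-\bigr)^-
\]
has $\mu\ge2\epsilon$, so we may take $\Omega=S^-$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:interval}$(i)$]
Let $\Phi=(1+\Omega)u^{-j}W$. The monomials in $\Lambda^-$ have $n\le0$ and $\wt\le0$. Hence $\Omega$ and $(1+\Omega)^{-1}-1$ are series in $u^{-1}$ which converge for $v(u)\le\frac12$ and whose coefficients have positive valuation. By Lemma \ref{lem:glue}, $\mathbf T(\Phi)$ is a $G_\infty$-stable lattice in $V_{k,a}$.

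The reduction of $\Phi$ is $u^{-j}W$, and $\varphi^2$ multiplies the first basis vector of this reduction by $u^{\delta-(p+1)j}$. So inertia acts on the reduction of the lattice through $\omega_2^{(p+1)j-\delta}$ and its conjugate. These characters are distinct, as $p+1\nmid\delta$, and the reduction is absolutely irreducible. All $G_\infty$-stable lattices in $V_{k,a}$ are therefore homothetic, and $\mathbf T(\Phi)$ is stable under $G_{\Q_p}$. The group $G_\infty$ surjects onto the tame quotient of $G_{\Q_p}$, and $\det\overline V_{k,a}=\omega^h$. The result follows.
\end{proof}

We will also need this lattice to first order, at two particular points.

\begin{lem}\label{lem:tangent}
Let $L=\Q_p(\varpi)$ with $\varpi^3=p$, and let $\nu\in\{\frac13,\frac23\}$. Put $e_\nu=E_{12}$ if $\nu=\frac13$, and $e_\nu=u^{-1}E_{21}$ if $\nu=\frac23$. Then
\[
\Omega\equiv\varpi\,(c\,e_\nu+d_1E_{11}+d_2E_{22})\pmod{\varpi^2}
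\]
for some $c\in\F_p^\times$ and $d_1,d_2\in\F_p$.
\end{lem}

\begin{proof}
Here $\epsilon=\frac19$. The monomial $e_\nu$ has degree $(-1,0)$ or $(0,-1)$, and $\wt(e_\nu)\le-\frac16$. Its coefficient in $1-P_\infty^\natural$ is $\pm Q_1(1)x$ or $\pm Q_2(1)y$ respectively, which has valuation $\frac13$ by Lemma \ref{lem:Q}. By Proposition \ref{prop:normal}, its coefficient in $\Omega$ differs from this by an element of valuation at least $\frac29+\frac16>\frac13$.

Any other negative monomial has $n\le-1$ if $\nu=\frac13$, and $m\le-1$ if $\nu=\frac23$. In both cases it has $\wt\le-\frac13$, so its coefficient in $\Omega$ has valuation at least $\frac19+\frac13>\frac13$. The coefficients of $E_{11}$ and $E_{22}$ have positive valuation. As $v(L^\times)=\frac13\Z$, this proves the lemma.
\end{proof}

\section{Counting the Slopes}

\subsection{Preparation}

We keep the good index $j$, and apply Section \ref{sec:ss} to $\overline\rho=\ind(\omega_2^{(p+1)j-\delta})$, which is a twist of $\ind(\omega_2^\delta)$. On the annulus $s-1<v(a)<s$ we use the coordinates $\xi_1=p^s/a$ and $\xi_2=a/p^{s-1}$. The ring of analytic functions bounded by $1$ on this annulus is
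\[
\mathcal A=\Z_p[[\xi_1,\xi_2]]/(\xi_1\xi_2-p).
\]
By Theorem \ref{thm:interval}$(i)$ and (S5), there is a local homomorphism $R\to R_k\to\mathcal A$ whose specialization at $a$ classifies $V_{k,a}$. Dividing by $\xi_2$ or by $\xi_1$, we obtain homomorphisms
\[
\theta_1:R\to\F_p[[\xi_1]],\qquad\theta_2:R\to\F_p[[\xi_2]].
\]

\begin{lem}\label{lem:branches}
The maps $\theta_1$ and $\theta_2$ are surjective, and each has kernel $\mathfrak p_1$ or $\mathfrak p_2$. If $\delta\ge3$, their kernels are distinct.
\end{lem}

\begin{proof}
The reduction of $\theta_i$ modulo $\xi_i^2$ is a tangent vector $t_i$ of $R/p$. Let $\varpi^3=p$. Evaluating at $\xi_i=\varpi$ and reducing modulo $\varpi^2$ kills the other coordinate, and identifies $\F_p[\xi_i]/\xi_i^2$ with $\Z_p[\varpi]/\varpi^2$. Thus $t_1$ and $t_2$ are the reductions modulo $\varpi^2$ of the lattices in Lemma \ref{lem:tangent}, with $\nu=\frac13$ and $\nu=\frac23$.

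A first order deformation of the $\varphi$-module $u^{-j}W$ has a matrix $(1+\varpi X)u^{-j}W$ with $X\in M_2(\F_p((u)))$. Changing the basis by $1+\varpi U$ adds $\tau(U)-U$ to $X$. Restriction to $G_\infty$ therefore gives a linear map from the tangent space of $R/p$ to the cokernel of $\tau-1$ on $M_2(\F_p((u)))$.

Call two monomials equivalent if a power of $\tau$ takes one to the other. For a negative monomial $e$, let $\ell_e(X)$ be the sum of the coefficients in $X$ of the monomials equivalent to $e$. These monomials are all negative, so the sum is finite. The linear form $\ell_e$ vanishes on $E_{11}$, on $E_{22}$ and on the image of $\tau-1$. By Lemma \ref{lem:tangent}, $\ell_{E_{12}}(t_1)\ne0$ and $\ell_{u^{-1}E_{21}}(t_2)\ne0$. Hence $t_1,t_2\ne0$, and $\theta_1,\theta_2$ are surjective.

Suppose that $\delta\ge3$. By \eqref{eq:taudeg}, the image under $\tau$ of a negative monomial has $m+n\le-5$. So neither $E_{12}$ nor $u^{-1}E_{21}$ is such an image, and these two monomials are inequivalent. Hence $t_1$ and $t_2$ are linearly independent, which forces $\ker\theta_1\ne\ker\theta_2$.

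Finally, $\ker\theta_i$ defines a point of $\mathrm{Spec}(R_k/p)$. By (S4) this scheme is the support of $M_J(\Theta/p)$, which is contained in $\mathrm{Spec}(R/\mathfrak p_1)\cup\mathrm{Spec}(R/\mathfrak p_2)$. So $\ker\theta_i$ contains $\mathfrak p_1$ or $\mathfrak p_2$. All these primes have one-dimensional quotients, and the inclusion is an equality.
\end{proof}

By (S3) we may write $\HH=\HH_\pi\oplus\HH'$, where all the irreducible subquotients of $\HH_\pi$ are $\pi$, and none of those of $\HH'$ is.

\begin{lem}\label{lem:other}
We have $M_{\HH'}(\sigma_1)=M_{\HH'}(\sigma_2)=0$. No eigenvalue $a$ of $T$ on $M_{\HH'}(\Theta)$ satisfies $s-1<v(a)<s$.
\end{lem}

\begin{proof}
By \eqref{eq:lowweight}, a map $\ind_{KZ}^G\sigma_i\to\HH'$ factors through the cokernel of a power of $T$. By (S1), all the constituents of this cokernel are $\pi$, so the map is zero.

Suppose that $a$ is an eigenvalue in the given range, and let $L=\Q_p(a)$. The $\Z_p$-dual of $M_{\HH'}(\Theta)$ is $\Hom_K(\Theta,\varprojlim\HH'[p^n])$. A primitive eigenvector thus gives a map
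\[
\ind_{KZ}^G(\Theta\otimes\OO_L)/(T-a)\longrightarrow\bigl(\varprojlim\HH'[p^n]\bigr)\otimes\OO_L
\]
with nonzero reduction. The target is torsion free, so the map factors through the lattice in (S2), which applies by \eqref{eq:small}. Reducing, we find that $\pi$ embeds in $\HH'$, a contradiction.
\end{proof}

\begin{lem}\label{lem:square}
There is a square matrix $\Xi$ over $R$ such that
\[
M_{\HH_\pi}(\lambda)\simeq\mathrm{coker}(\Xi)\otimes_RM_J(\lambda)
\]
for $\lambda=\sigma_1,\sigma_2,\Theta$, compatibly with $T$.
\end{lem}

\begin{proof}
As $\HH_\pi$ is injective over $K$, Frobenius reciprocity shows that $\Ext^1_G(\ind_{KZ}^G\sigma_1,\HH_\pi)$ vanishes. Here extensions are taken with central character $\zeta$. So (S1) gives an exact sequence
\begin{multline*}
0\to\Hom_G(\pi,\HH_\pi)\to\Hom_K(\sigma_1,\HH_\pi)\\
\xrightarrow{\ T\ }\Hom_K(\sigma_1,\HH_\pi)\to\Ext^1_G(\pi,\HH_\pi)\to0.
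\end{multline*}
The two middle terms are finite dimensional. Hence the outer terms have the same dimension, say $r$.

The injective envelope of $\HH_\pi$ is then $J^r$, and $\Hom_G(\pi,J^r/\HH_\pi)$ embeds in $\Ext^1_G(\pi,\HH_\pi)$. So $J^r/\HH_\pi$ also embeds in $J^r$, and we get an exact sequence $0\to\HH_\pi\to J^r\to J^r$. By (S3), the last map is a matrix over $R$. Applying $\Hom_K(\lambda,\,\cdot\,)^\vee$ gives the result, with $\Xi$ the transpose of this matrix. For $\Theta$ we pass to the limit, which is exact on compact modules.
\end{proof}

\subsection{The slopes in one interval}

\begin{proof}[Proof of Theorem \ref{thm:interval}$(ii)$]
Let $d$ be the number of slopes in $(s-1,s)$. By part $(i)$, the corresponding eigenforms are among those counted by $\ii(k)$. By Section \ref{sec:coh} and Lemma \ref{lem:other}, exactly $2d$ eigenvalues of $T$ on $M_{\HH_\pi}(\Theta)[1/p]$ lie in the annulus $s-1<v(a)<s$.

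Let $F=\det\Xi\in R$. By Lemma \ref{lem:square}, (S4) and (S5), the multiplicity of $a$ as an eigenvalue is the order of vanishing of $F$ at $a$. So $2d$ is the number of zeros of $F$ on the annulus.

Let $r_i$ be the order of the power series $\theta_i(F)$. Suppose that $\ker\theta_i=\mathfrak p_l$, and that $\sigma_l$ has weight $w$. Then $M_J(\sigma_l)\simeq\F_p[[\xi_i]]$ by Lemma \ref{lem:branches}. Lemmata \ref{lem:other} and \ref{lem:square} and equation \eqref{eq:lowweight} give
\[
r_i=\dim_{\F_p}\bigl(\mathrm{coker}(\Xi)\otimes_R\F_p[[\xi_i]]\bigr)=\dim_{\F_p}M_\HH(\sigma_l)=2\mm(w).
\]
If $\delta\ge3$, both $\sigma_1$ and $\sigma_2$ occur in this way, by Lemma \ref{lem:branches}. If $\delta=1$, their weights are $2$ and $p+1$, and $\mm(2)=\mm(p+1)$. In both cases
\[
r_1+r_2=2\mm(\delta+1)+2\mm(p+2-\delta).
\]

Now write the image of $F$ in $\mathcal A$ as $f_0+\sum_{n\ge1}(f_n\xi_1^n+f_{-n}\xi_2^n)$ with $f_n\in\Z_p$, and regard it as a Laurent series in $\xi_1$. For $v(\xi_1)$ close to $0$ its dominant term has exponent $r_1$. For $v(\xi_1)$ close to $1$ its dominant term has exponent $-r_2$. By the theory of Newton polygons, $F$ has $r_1+r_2$ zeros on the annulus. Thus $2d=r_1+r_2$.
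\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:trains}]
Here $A=n$ and $\delta=p+2-w\ge3$. Condition $(i)$ of Definition \ref{def:good} holds because $2\le A\le p-1$. Condition $(ii)$ holds because $0<C<p$ and $D\equiv j-\delta\not\equiv0\pmod p$. The number $\binom{n-1}j$ is prime to $p$. The product $j!\binom Dj=(pn-\delta+1)_j$ has valuation $0$ if $j<\delta$, and $1$ if $j>\delta$. So $s(j)$ has the stated value, and Theorem \ref{thm:interval} applies.
\end{proof}

\subsection{The number of intervals}

It remains to show that different good indices give different intervals, and that there are many of them.

\begin{lem}\label{lem:distinct}
If $j'<j$ are both good for $k$, then $s(j')<s(j)$.
\end{lem}

\begin{proof}
We mark the quantities attached to $j'$ with a prime. Put $d=j-j'\ge1$ and $n=A'-A\ge0$. Then
\[
2d=(p-1)n+\delta-\delta',\qquad C'=C+n+d,\qquad D'=D+n+d.
\]
The multiples of $p$ in $(B,B']$ are $pA,\dots,p(A'-1)$, so $v(B'!/B!)=n+v((A)_n)$. From
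\[
s(j)=j+v\left(\frac{(A-1)!\,B!}{(C-1)!\,D!}\right)
\]
we obtain
\begin{align*}
s(j')-s(j)&=n-d+2v((A)_n)-v((C)_{n+d})-v((D+1)_{n+d})\\
&\le n-d-v(C)-v\left(\frac{(C+1)_n}{(A)_n}\right)-v\left(\frac{(D+1)_n}{(A)_n}\right).
\end{align*}
If $n=0$, this is negative.

Let $n\ge1$ and $0\le l<n$. Since $A+l=A'-1-(n-1-l)$ and both indices are good, we have $v(A+l)\le\min(l,n-1-l)\le(n-1)/2$. Lemma \ref{lem:poch} then gives
\[
s(j')-s(j)\le2n-1-d-v(C).
\]
As $\delta'\le p-2$, we have $2d\ge(p-1)(n-1)+\delta+1\ge4n+\delta-3$. If $\delta\ge3$, then $d\ge2n$. If $\delta=1$, then $d\ge2n-1$ and $v(C)=1$. In both cases $s(j')-s(j)<0$.
\end{proof}

\begin{lem}\label{lem:many}
The number of good indices of type $\delta$ is at least
\[
c\cdot\frac{2k}{p^2-1}-O(\log k),
\]
where $c=c_p$ if $\delta\ge3$, and $c=c'_{p,k}$ if $\delta=1$.
\end{lem}

\begin{proof}
The indices of type $\delta$ are parametrized by $A$, and
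\[
2j=h+\delta-(p-1)A,\qquad2C=(p+1)A-h-\delta,\qquad D=C+h.
\]
The inequalities $j\ge1$ and $C\ge1$ confine $A$ to an interval in $[1,k]$ containing $\frac{2k}{p^2-1}+O(1)$ integers.

For each $l\ge1$, condition $(i)$ of Definition \ref{def:good} removes at most two residue classes modulo $p^{l+1}$. It removes nothing once $p^{l+1}>k+l$. Together these conditions remove a proportion at most $\sum_{l\ge1}2p^{-l-1}=\frac2{p(p-1)}$ of the interval, up to $O(\log k)$ elements.

If $\delta\ge3$, the remaining conditions say that $p\nmid A(A-1)CD$. They remove at most four residue classes modulo $p$.

If $\delta=1$, the condition $v(C)=1$ selects $p-1$ residue classes modulo $p^2$. On these classes $A\equiv k$ and $D\equiv k-1$ modulo $p$. So the remaining condition $p\nmid A(A-1)D$ holds whenever $p\nmid k(k-1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:density}]
The intervals $(s(j)-1,s(j))$ attached to the good indices contain no integers, and they are disjoint by Lemma \ref{lem:distinct}. We add up the counts of Theorem \ref{thm:interval}$(ii)$, using Lemma \ref{lem:many}. As $\delta$ runs over $3,5,\dots,p-2$, each of $\delta+1$ and $p+2-\delta$ runs over $4,6,\dots,p-1$. These types therefore contribute at least
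\[
c_p\cdot\frac{2k}{p^2-1}\cdot2\sum_{w=4}^{p-1}\mm(w)-O(\log k).
\]
By Lemma \ref{lem:mass}, the type $\delta=1$ contributes at least $c'_{p,k}\cdot\frac{2k}{p^2-1}\cdot2\mm(2)-O(\log k)$. This proves the inequality.

If $p$ is not $\Gamma_0(N)$-regular, then $\mm(w)>0$ for some even $w\le(p+3)/2\le p-1$. The remaining assertions follow from the formula for $\dim S_k(\Gamma_0(N))$.
\end{proof}

\end{document}
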